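\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem*{result}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Id}{\mathit{Id}}
\newcommand{\trace}{\mathop{\mathrm{tr}}\nolimits}
\newcommand{\grad}{\mathop{\mathrm{grad}}\nolimits}
\newcommand{\g}[1]{\langle #1\rangle}

\begin{document}
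\title[Hamiltonian 2-forms and exponential families]
{Hamiltonian 2-forms and the classification\\ of quadratic exponential families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the natural exponential families on $\R^n$ whose variance is a
quadratic function of the mean: up to affine equivalence, they are the products
of simple quadratic families and Wishart families. This solves a problem posed
by Letac in 1989, and extends Morris's theorem to all dimensions. We regard the
variance function as the Gram matrix of commuting Killing vector fields of a
K\"ahler metric. Even when a radial cubic term is allowed, the normalized Ricci
form is a hamiltonian $2$-form. Order zero gives the quadratic families, while
positive order leads to an explicit list extending that of Letac and Mora.
\end{abstract}
\maketitle

A natural exponential family on a real vector space $E$ of dimension $n$ is
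determined by its {\it variance function}, which expresses the covariance
$V(\sigma)\in S^2E$ of a member of the family in terms of its mean
$\sigma\in E$. For $n=1$, Morris~\cite{morris} showed that $V$ is a polynomial
of degree at most two for exactly six types of family: gaussian, Poisson,
binomial, negative binomial, gamma and hyperbolic. The same laws underlie the
orthogonal polynomials of Meixner~\cite{meixner} and the regression theorem of
Laha and Lukacs~\cite{laha}. Letac and Mora~\cite{LM} later found that degree
three gives six further types.

Letac~\cite{letac} posed the problem of finding all {\it quadratic} families,
those with $\deg V\leq 2$, in dimension $n>1$, and solved it when $V$ is
affine. Casalis solved it when $V$ is homogeneous~\cite{casalis1}, obtaining the
Wishart families on symmetric cones, and when $V$ is {\it simple}, meaning that
its quadratic part is a multiple of $\sigma\otimes\sigma$~\cite{casalis2}. The
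families in which each $V_{rr}$ depends only on $\sigma_r$ were determined
in~\cite{diag}. All these results restrict the form of $V$ in advance, and as
far as we know the general problem has remained open. In this paper we solve it.
We treat at the same time the more general variance functions
\begin{equation}\label{eq:main}
V(\sigma)=\g{a,\sigma}\,\sigma\otimes\sigma+Q(\sigma),
\qquad a\in E^*,\quad \deg Q\leq 2,
\end{equation}
which for $n=1$ are the cubic polynomials.

We use momentum coordinates as in the work of Apostolov, Calderbank and
Gauduchon~\cite{ACG} on hamiltonian $2$-forms. They start with a differential
condition on the Bochner tensor of a K\"ahler metric, and observe that it makes
the normalized Ricci form hamiltonian. This form generates commuting Killing
vector fields, and in momentum coordinates the metric is then described by
polynomials. We travel in the opposite direction. An exponential family defines
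a K\"ahler metric on a tube domain (see~\cite{shima,molitor}), on which the
imaginary translations are commuting Killing fields with momentum map $\sigma$
and Gram matrix $V$. Equation~\eqref{eq:main} turns out to say precisely that
the Bochner tensor is parallel. Hence there is a hamiltonian $2$-form, and its
Killing vector field is $a$.

The classification divides according to the order of this $2$-form, that is, the
number of its non-constant eigenvalues. If the order is zero, the metric is
locally symmetric. The family then splits along the de Rham decomposition, and a
prolongation argument shows that each factor is simple or homogeneous. If the
order is positive, the metric is Bochner-flat. The family then lies in a class
introduced by Hassairi~\cite{has1,has2}, who described it by means of $n+3$
orbits of $GL(n+1,\R)$. Not every point of such an orbit corresponds to a
positive measure, and we determine those which do.

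The paper is organized as follows. Section~\ref{s:kahler} sets up the K\"ahler
geometry of an exponential family. In section~\ref{s:ham} we find the
hamiltonian $2$-form and establish the dichotomy just described. The main result,
the classification of quadratic families, is proved in section~\ref{s:quad},
with an application to quadratic regression. Section~\ref{s:bf} treats the
Bochner-flat families.

To state the results, let $b$ denote any one of the functions
\begin{equation}\label{eq:b}
\begin{gathered}
b=1\ \ \text{(on $\R^0$)},\qquad\quad b(y)=\cos y\ \ (|y|<\tfrac\pi2),\\
b(y)=y_0-\tfrac12|y'|^2\quad (y=(y_0,y')\in\R\times\R^q,\ q\geq0).
\end{gathered}
\end{equation}
We call a vector $\beta$ in the $y$-space {\it passive} if $\beta=0$, or if $b$
is of the third kind, $\beta'=0$ and $\beta_0>0$. Otherwise $\beta$ is
{\it active}.

\begin{result}
Let $\cF$ be a natural exponential family of dimension $n$ whose variance
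function has the form~\eqref{eq:main}.
\begin{enumerate}
\item If $a=0$, then $\cF$ is affinely equivalent to a product of families with
cumulant functions from the following list\textup:
\begin{itemize}
\item $u^2/2$ and $e^u$, in one variable\textup;
\item $N\log\bigl(1+\sum_i e^{x_i}\bigr)$, where $N$ is a positive
integer\textup;
\item $-p\log\bigl(b(y)-\sum_i e^{x_i}\bigr)$, where $p>0$ and the sum may be
empty\textup;
\item $-p\log\det(-u)$ on a simple euclidean Jordan algebra of rank $r\geq2$ and
Peirce constant $d$, where $p\in\{\frac d2,\ldots,\frac{(r-1)d}2\}$ or
$p>\frac{(r-1)d}2$.
\end{itemize}
Conversely, any such product is quadratic.
\item If $a\neq0$ and $n\geq2$, then up to affine equivalence the cumulant
function of $\cF$ is the least root $k$ of an equation
\begin{equation*}
\textstyle\sum_{i=1}^m e^{x_i-\alpha_ik}=b(y-\beta k),
\end{equation*}
where $(x,y)$ ranges over a hyperplane in $\R^{n+1}$ transverse to
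$(\alpha,\beta)$, and one of the following holds\textup:
\begin{itemize}
\item $\beta$ is active and no $\alpha_i$ is positive\textup;
\item $\beta$ is passive and exactly one $\alpha_i$ is positive\textup;
\item $\beta=0$ and, for some positive integer $N$, the $N\alpha_i$ are integers
$\leq1$, at least two of which equal $1$.
\end{itemize}
Conversely, any such equation defines a family satisfying~\eqref{eq:main}.
\end{enumerate}
\end{result}
This combines Proposition~\ref{p:order} with Theorems~\ref{t:quad}
and~\ref{t:cubic} below.

\tableofcontents

\section{The K\"ahler geometry of an exponential family}\label{s:kahler}

Here we fix notation, and recall how curvature is expressed in momentum
coordinates. We use the summation convention in
sections~\ref{s:kahler}--\ref{s:quad}.

\subsection{Variance functions}

Let $\mu$ be a positive measure on $E$ which is not carried by an affine
hyperplane. Let $\Theta\subseteq E^*$ be the interior of the set on which the
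{\it cumulant function}
\begin{equation*}
k(u)=\log\int_E e^{\g{u,Y}}\,d\mu(Y)
\end{equation*}
is finite, and assume $\Theta\neq\emptyset$. The natural exponential family
$\cF$ generated by $\mu$ consists of the probabilities $e^{\g{u,Y}-k(u)}\mu$ for
$u\in\Theta$. The function $k$ is analytic and strictly convex, and the mean and
covariance are
\begin{equation*}
\sigma_r=\frac{\partial k}{\partial u^r},\qquad
V_{rs}=\frac{\partial^2k}{\partial u^r\partial u^s}.
\end{equation*}
The $\sigma_r$ are coordinates on $\Theta$. Writing
$\partial^i=\partial/\partial\sigma_i$, we have
$\partial/\partial u^l=V_{li}\partial^i$, and so
\begin{equation}\label{eq:sym}
V_{li}\,\partial^iV_{rs}\quad\text{is symmetric in $l,r,s$.}
\end{equation}

We shall use two classical facts about Laplace transforms~\cite{widder}.
\begin{lemma}\label{l:laplace}
\begin{enumerate}
\item A signed measure is determined by its Laplace transform on any nonempty
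open set where the latter converges absolutely.
\item Let $f$ be real analytic on a convex open set $\Omega$. If the Laplace
transform of a positive measure agrees with $f$ on a nonempty open subset of
$\Omega$, then it is finite and equal to $f$ throughout $\Omega$.
\end{enumerate}
\end{lemma}
The second is Landau's theorem, applied along line segments. The first implies
that if $k$ is locally a sum of functions on complementary subspaces of $E^*$,
then $\cF$ is a product of exponential families.

\subsection{The curvature in momentum coordinates}

On the tube $M=\Theta+iE^*$, with holomorphic coordinates $z^r=u^r+it^r$,
consider the K\"ahler structure
\begin{equation*}
g=V_{rs}(du^rdu^s+dt^rdt^s),\qquad \omega=d\sigma_r\wedge dt^r.
\end{equation*}
The vector fields $\partial/\partial t^r=J\grad_g\sigma_r$ are Killing and have
Gram matrix $V$. This is the toric case of the description of hamiltonian torus
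actions in~\cite[\S3.1]{ACG}; see also~\cite{abreu}.

We use the frame $\partial/\partial z^r$ to identify each space $T^{1,0}M$ with
$T:=E^*\otimes\C$. For $x\in T$ and $\eta\in T^*$, define endomorphisms
$\Gamma_x(\sigma)$ and $\cR(\eta)_x$ of $T$ by
\begin{equation*}
(\Gamma_xy)^i=(\partial^iV_{rs})x^ry^s,\qquad
(\cR(\eta)_xy)^i=\cR^{ij}_{rs}\,\eta_jx^ry^s,\qquad
\cR^{ij}_{rs}=\partial^i\partial^jV_{rs}.
\end{equation*}

\begin{lemma}\label{l:curv}
\begin{enumerate}
\item For constant $x,y,w\in T$, we have $\nabla_xy=\frac12\Gamma_xy$ and
$\nabla_{\bar w}y=0$, and $[\nabla_x,\nabla_{\bar w}]=-\frac14\cR(V\bar w)_x$.
Thus $\cR$ is a constant multiple of the curvature, viewed as a self-adjoint
endomorphism of $S^2T^{1,0}M$.
\item Let $S$ be a field of self-adjoint endomorphisms of $S^2T^{1,0}M$ whose
components depend only on $\sigma$. Then $S$ is parallel if and only if its
components are constant. In this case $\Gamma_x(\sigma)\cdot S=0$ for all $x$
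and $\sigma$, where $\gl(T)$ acts on tensors by derivations.
\end{enumerate}
\end{lemma}
\begin{proof}
On functions of $\sigma$, both $\partial/\partial z^l$ and
$\partial/\partial\bar z^l$ act as $\frac12V_{li}\partial^i$. As
$g_{r\bar s}=\frac12V_{rs}$, equation~\eqref{eq:sym} shows that the Christoffel
symbols $g^{i\bar l}\partial g_{s\bar l}/\partial z^r$ are
$\frac12\partial^iV_{rs}$, and (i) follows.

In (ii), the components of $\nabla_{\bar w}S$ are
$\frac12\bar w^lV_{li}\partial^iS$, which vanish for all $w$ exactly when $S$ is
constant. Since $\nabla_wS$ is the adjoint of $\nabla_{\bar w}S$, it then
vanishes too. For constant $S$ it equals $\frac12\Gamma_w\cdot S$.
\end{proof}

\section{The hamiltonian $2$-form}\label{s:ham}

We now identify the geometric meaning of~\eqref{eq:main}. Throughout this
section $n\geq2$.

\subsection{Families with parallel Bochner tensor}

There are unique tensors $W$ and $\Phi$, with $W$ tracefree, such that
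\begin{equation}\label{eq:dec}
\cR^{ij}_{rs}=W^{ij}_{rs}+\Psi^i_r\delta^j_s+\Psi^i_s\delta^j_r
+\Psi^j_r\delta^i_s+\Psi^j_s\delta^i_r,\qquad
\Psi=\Phi+\tfrac12(\trace\Phi)\Id.
\end{equation}
Both are self-adjoint. The contraction of $\cR$ is
$(n+2)\bigl(\Phi+(\trace\Phi)\Id\bigr)$. Hence, up to constant factors, $W$ is
the Bochner tensor and $\Phi$ is the endomorphism of $T^{1,0}M$ associated to
the normalized Ricci form of~\cite{ACG}.

\begin{defn}[\cite{ACG}]
A real $(1,1)$-form, with associated endomorphism $\Phi$, is {\it hamiltonian}
if $\nabla_{\bar w}\Phi=g(\cdot,\bar w)\,\grad^{1,0}\trace\Phi$ for all
$(1,0)$-vectors $w$. Its {\it order} is the number of its non-constant
eigenvalues.
\end{defn}

By~\cite[\S2.1]{ACG}, the normalized Ricci form is hamiltonian if and only if
the Bochner tensor is co-closed. In our coordinates the hamiltonian equation is
\begin{equation}\label{eq:ham}
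\partial^j\Phi^i_r=a^i\delta^j_r,\qquad\text{where}\quad
a^i=\partial^i\trace\Phi.
\end{equation}

\begin{prop}\label{p:parallel}
The variance function has the form~\eqref{eq:main} if and only if the Bochner
tensor is parallel. In this case the normalized Ricci form is hamiltonian, and
\begin{equation*}
\Phi=\Phi_0+a\otimes\sigma
\end{equation*}
with $\Phi_0$ constant. Here $a\otimes\sigma$ is the map
$y\mapsto\g{y,\sigma}a$.
\end{prop}
\begin{proof}
The hessian of $\g{a,\sigma}\sigma_r\sigma_s$ has the form~\eqref{eq:dec} with
$W=0$ and $\Phi=a\otimes\sigma$, while the hessian of $Q$ is constant.
So~\eqref{eq:main} implies that $W$ is constant, hence parallel by
Lemma~\ref{l:curv}, and that $\Phi$ is as stated.

Conversely, if $W$ is parallel, then it is constant and~\eqref{eq:ham} holds.
Differentiation gives $(\partial^la^i)\delta^j_r=(\partial^ja^i)\delta^l_r$, so
$a$ is constant because $n\geq2$. Thus $\Phi-a\otimes\sigma$ is constant, and
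$V-\g{a,\sigma}\sigma\otimes\sigma$ has constant hessian.
\end{proof}

\subsection{The order}

The following dichotomy is a case of the theorem of Matsumoto and
Tanno~\cite{MT} on parallel Bochner tensors. It has a short proof in momentum
coordinates.

\begin{prop}\label{p:order}
Suppose that $V$ has the form~\eqref{eq:main}.
\begin{enumerate}
\item If $a=0$, then $\Phi$ has order zero and $g$ is locally symmetric.
\item If $a\neq0$, then $\Phi$ has positive order and $W=0$.
\end{enumerate}
\end{prop}
\begin{proof}
If $a=0$ then $\Phi$ and $\cR$ are constant, and Lemma~\ref{l:curv} gives (i).

If $a\neq0$ then $\trace\Phi$ is not constant, so the order is positive. By
Lemma~\ref{l:curv}, the annihilator of $W$ in $\gl(T)$ contains
$\Gamma_x(\sigma)$ for $\sigma$ in an open set. It therefore contains the
quadratic part of this polynomial in $\sigma$, which is
\begin{equation*}
\bigl(\g{x,\sigma}a+\g{a,\sigma}x\bigr)\otimes\sigma
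+\g{a,\sigma}\g{x,\sigma}\Id.
\end{equation*}
It also contains $\Id$. When $\g{a,\sigma}\neq0$, the map
$x\mapsto\g{x,\sigma}a+\g{a,\sigma}x$ is invertible. Hence the annihilator
contains $v\otimes\sigma$ for every $v\in T$ and every such $\sigma$, and so is
all of $\gl(T)$. By Schur's lemma $W$ is a scalar on $S^2T$, and being
tracefree, it vanishes.
\end{proof}

\section{Classification of quadratic families}\label{s:quad}

In this section $n\geq1$ and $\deg V\leq2$. Thus $\cR$ is constant and parallel,
and $\Gamma_x(\sigma)=\Gamma_x(0)+\cR(\sigma)_x$. We shall reduce the
classification to the following two theorems of Casalis.
\begin{itemize}
\item If $V-c\,\sigma\otimes\sigma$ is affine for some $c\in\R$, then $\cF$ is
affinely equivalent to a product of gaussian and Poisson families, or to a
family with cumulant function $N\log(1+\sum_i e^{x_i})$ or
$-p\log(b(y)-\sum_i e^{x_i})$. These are the $2n+4$ types of~\cite{casalis2};
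the case $c=0$ is in~\cite{letac}, and the case $n=1$ in~\cite{morris}.
\item If $V$ is homogeneous of degree two, then $\cF$ is linearly equivalent to
a Wishart family on a symmetric cone~\cite{casalis1}. Such a family is a product
of Wishart families on irreducible cones. These have cumulant function
$-p\log\det(-u)$, with $p\neq0$ in the Gindikin set~\cite{FK}.
\end{itemize}
Conversely, all the families just named are quadratic.

\subsection{Splitting the family}

Let $\fk\subseteq\gl(T)$ be the span of the operators $\cR(\eta)_x$. By
Lemma~\ref{l:curv} this is the complex span of the curvature operators at any
point of $M$. These operators annihilate $\cR$, since $\cR$ is parallel, so
$\fk$ is a Lie algebra. For every mean $\sigma$, it is stable under taking
adjoints with respect to the hermitian form $V(\sigma)(x,\bar y)$.

\begin{prop}\label{p:split}
A quadratic family is linearly equivalent to a product of quadratic families,
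for each of which either $\cR=0$ or $\fk$ is nonzero and acts irreducibly.
\end{prop}
\begin{proof}
Fix $\sigma$ and write $T=T_0\oplus T_1\oplus\cdots\oplus T_N$ orthogonally,
where $T_0$ is the subspace annihilated by $\fk$ and the other summands are
irreducible. If $x\in T_i$ and $y\in T_j$ with $i\neq j$, then
$\cR(\eta)_xy=\cR(\eta)_yx$ lies in $T_i\cap T_j$, and so vanishes. It follows
that $\fk=\fk_1\oplus\cdots\oplus\fk_N$, where $\fk_j$ acts nontrivially only on
$T_j$. In particular the $T_j$ are the isotypic components of $T$. They are
therefore independent of $\sigma$, and orthogonal for every $\sigma$.

We claim that they are real. Since $\cR$ is real, complex conjugation preserves
$T_0$ and permutes the other summands. Suppose $\overline{T_j}\neq T_j$. Then
these two summands are orthogonal, which means that $V(\sigma)(x,y)=0$ for all
$x,y\in T_j$ and all $\sigma$. Differentiating twice, we get $\cR(\eta)_xy=0$
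for $x,y\in T_j$. Thus $\fk_j=0$, a contradiction.

Hence $E^*$ is a direct sum of real subspaces which are orthogonal for the
hessian of $k$ at every point. So $k$ is locally a sum of functions on these
subspaces, and $\cF$ is a product. The factor corresponding to $T_0$ has
$\cR=0$, and the factor corresponding to $T_j$ has Lie algebra $\fk_j$.
\end{proof}

\subsection{The irreducible factors}

For a Lie subalgebra $\fh\subseteq\gl(T)$, the {\it prolongation} $\fh^{(l)}$ is
the space of symmetric $(l+1)$-linear maps $B\colon T^{l+1}\to T$ such that
$B(x_1,\ldots,x_l,\cdot)\in\fh$ for all $x_1,\ldots,x_l$. We need the following
theorem of Cartan and Kobayashi--Nagano~\cite{KN}; the complete list of algebras
is also tabulated in~\cite{MS}.

\smallskip\noindent{\it Let $\fh$ be a complex Lie algebra acting irreducibly on
$T$, with $\fh^{(1)}\neq0$. Then either $\fh$ contains $\mathfrak{sl}(T)$, or it
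contains $\mathfrak{sp}(T)$ for some symplectic form, or else
$\dim\fh^{(1)}=\dim T$ and $\fh^{(2)}=0$.}
\smallskip

\begin{prop}\label{p:irred}
If $\fk$ is nonzero and acts irreducibly, then either $V$ is simple, or it is
homogeneous after a translation of $E$.
\end{prop}
\begin{proof}
Let $\fh\subseteq\gl(T)$ be the annihilator of $\cR$. It contains $\fk$, so it
acts irreducibly. By Lemma~\ref{l:curv}, $\Gamma(\sigma)\in\fh^{(1)}$ for all
$\sigma$ in an open set. Hence $\fh^{(1)}$ contains $\Gamma(0)$ and every
$\cR(\eta)$, and in particular it is nonzero.

If $\fh$ contains $\mathfrak{sl}(T)$ or $\mathfrak{sp}(T)$, then it acts
irreducibly on $S^2T$. So $\cR$ is a scalar, which says that $V$ is simple.

Otherwise $\dim\fh^{(1)}=n$ and $\fh^{(2)}=0$. The map $\eta\mapsto\cR(\eta)$
from $T^*$ to $\fh^{(1)}$ is nonzero and $\fh$-equivariant. It is therefore
injective, and so an isomorphism. Thus $\Gamma(0)=-\cR(\sigma^0)$ for a unique
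$\sigma^0$, which is real by uniqueness. We move the origin of $E$ to
$\sigma^0$. The linear part of $V$ then vanishes:
\begin{equation*}
V_{rs}=\tfrac12\cR^{ij}_{rs}\sigma_i\sigma_j+C_{rs}.
\end{equation*}
The terms of degree one in~\eqref{eq:sym} show that $C_{li}\cR^{ij}_{rs}$ is
symmetric in $l,r,s$. In other words $(w,x,y)\mapsto\cR(Cw)_xy$ is symmetric,
and so belongs to $\fh^{(2)}=0$. Thus $\cR(Cw)=0$ for all $w$, and $C=0$ by
injectivity.
\end{proof}

A factor with $\cR=0$ has affine variance, and so is simple. Together with the
theorems of Casalis, Propositions~\ref{p:split} and~\ref{p:irred} therefore
solve Letac's problem.

\begin{thm}\label{t:quad}
A natural exponential family is quadratic if and only if it is affinely
equivalent to a product of simple quadratic families and Wishart families on
irreducible symmetric cones.
\end{thm}

\begin{rem}
In complex geometry, the rigidity in Proposition~\ref{p:irred} has a counterpart
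in the uniqueness of equivariant compactifications of $\C^n$, proved by Fu and
Hwang~\cite{FH}. There too projective space is the exception.
\end{rem}

\subsection{Quadratic regression}

As an application, we extend the theorem of Laha and Lukacs to random vectors
with exponential moments.

\begin{cor}
Let $Y,Y'$ be independent random vectors in $E$ with the same law $\mu$. Suppose
that $\mu$ is not carried by an affine hyperplane and has finite Laplace
transform near $0$. If
\begin{equation*}
{\mathbb E}\bigl[(Y-Y')\otimes(Y-Y')\,\big|\,Y+Y'\bigr]
\end{equation*}
is a polynomial of degree at most two in $Y+Y'$, then $\mu$ belongs to one of
the families of Theorem~\textup{\ref{t:quad}}.
\end{cor}
\begin{proof}
Write the polynomial as $q_2(S\otimes S)+q_1(S)+q_0$, where $S=Y+Y'$ and
$q_2\in\mathrm{End}(S^2E)$. Multiplying by $e^{\g{u,S}-2k(u)}$ and taking
expectations gives
\begin{equation*}
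2(\Id-q_2)V=4q_2(\sigma\otimes\sigma)+2q_1(\sigma)+q_0.
\end{equation*}
If a linear form $\lambda$ on $S^2E$ satisfies $\lambda\circ q_2=\lambda$, this
shows that $\lambda(\sigma\otimes\sigma)$ is affine on an open set, so
$\lambda=0$. Hence $\Id-q_2$ is invertible and $V$ is quadratic.
\end{proof}

\section{Bochner-flat families}\label{s:bf}

Suppose now that $n\geq2$ and $W=0$. By Proposition~\ref{p:order}, this includes
the case of positive order. Integrating~\eqref{eq:dec}, we see that the
hypothesis is equivalent to
\begin{equation}\label{eq:bf}
V(x,y)=\g{a,\sigma}\g{x,\sigma}\g{y,\sigma}
+\g{Ax,\sigma}\g{y,\sigma}+\g{x,\sigma}\g{Ay,\sigma}+\g{B(x,y),\sigma}+C(x,y)
\end{equation}
for $x,y\in E^*$, where $a,A,B,C$ are constant.

\subsection{The cumulant hypersurface}

Let $\hat E$ be the $(n+1)$-dimensional space of affine functions on $E$. Let
$\nu\in\hat E$ be the constant function $1$, and write $X=x+x_0\nu$ with
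$x\in E^*$. Put
\begin{equation*}
\hat k(X)=\log\int e^X\,d\mu=k(x)+x_0,\qquad \cS=\{\hat k=0\}.
\end{equation*}
Thus $\cS$ is the graph of $-k$, and $\cF$ is determined by the pair
$(\cS,\nu)$. At the point with mean $\sigma$, the tangent space to $\cS$ is
$H_\sigma=\{Y:Y(\sigma)=0\}$. We evaluate $V$ on elements of $\hat E$ by taking
their linear parts. For $b$ as in~\eqref{eq:b}, let
\begin{equation*}
\cS_b=\bigl\{(x,y)\in\R^{n+1}:\textstyle\sum_{i=1}^m e^{x_i}=b(y)\bigr\}.
\end{equation*}
There are $n+3$ such hypersurfaces.

The next result is a form of Hassairi's description of this class by
orbits~\cite{has1,has2}. We give a proof because we need the equation of $\cS$.
The lorentzian algebra which appears is the analogue here of the Lie algebra
$\mathfrak{su}(n+1,1)$ in Bryant's study of Bochner-flat metrics~\cite{bryant}.

\begin{prop}\label{p:hyp}
$V$ has the form~\eqref{eq:bf} if and only if there are affine coordinates
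$(x,y)$ on $\hat E$ in which $\cS$ is an open subset of some $\cS_b$.
\end{prop}
\begin{proof}
We first note that~\eqref{eq:bf} holds if and only if there is a constant
commutative product $\circ$ on $\hat E$ with
\begin{equation}\label{eq:circ}
V(X,Y)=(X\circ Y)(\sigma)\qquad\text{for all } X,Y\in H_\sigma.
\end{equation}
Indeed $\g{x,\sigma}=-x_0$ on $H_\sigma$, so~\eqref{eq:bf} gives~\eqref{eq:circ}
with $X\circ Y=x_0y_0a-y_0Ax-x_0Ay+B(x,y)+C(x,y)\nu$. For the reverse
implication, substitute $x-\g{x,\sigma}\nu$ and $y-\g{y,\sigma}\nu$
in~\eqref{eq:circ}.

Suppose $\cS\subseteq\cS_b$ and let $f=\sum_i e^{x_i}-b(y)$.
Then~\eqref{eq:circ} says that $f''(X,Y)=f'(X\circ Y)$ along $\cS$. For the
three kinds of $b$, this holds respectively with
\begin{equation*}
X\circ Y=(X_iY_i),\qquad (X_iY_i+X_yY_y;\,0),\qquad
(X_iY_i;\,-X'\cdot Y',0).
\end{equation*}

Conversely, assume~\eqref{eq:circ}. We proceed in three steps.

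\smallskip\noindent{\it Step 1.} Consider the connection
$D_XY=\partial_XY+X\circ Y$ on $\hat E$. If $X,Y$ are vector fields tangent to
$\cS$, then differentiating $Y(\sigma)=0$ gives
$(\partial_XY)(\sigma)=-V(X,Y)$. So $\cS$ is totally geodesic for $D$. The
curvature
\begin{equation*}
R(X,Y)Z=X\circ(Y\circ Z)-Y\circ(X\circ Z)
\end{equation*}
therefore lies in $H_\sigma$ whenever $X,Y,Z$ do. As the $H_\sigma$ form an open
set of hyperplanes, the same holds for every hyperplane. Hence
$R(X,Y)Y\in\mathrm{span}(X,Y)$ for all $X,Y$.

For fixed $Y$, the map $X\mapsto R(X,Y)Y$ thus induces a scalar on
$\hat E/\R Y$. This scalar is $\frac1n$ times the trace, so it has the form
$P(Y,Y)$ with $P$ a symmetric bilinear form. Put
$R'(X,Y)Z=R(X,Y)Z-P(Y,Z)X+P(X,Z)Y$. Then $R'(X,Y)Y=c(X,Y)Y$, where $c$ is
bilinear and skew. By the Bianchi identity, this forces
\begin{equation*}
3R'(X,Y)Z=2c(X,Y)Z+c(X,Z)Y-c(Y,Z)X.
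\end{equation*}
The trace over $Z$ is zero on the left and $(2n+4)c(X,Y)$ on the right. So $c=0$
and $R(X,Y)Z=P(Y,Z)X-P(X,Z)Y$.

\smallskip\noindent{\it Step 2.} Make $\cA=\R\mathbf e\oplus\hat E$ into a
commutative algebra with unit $\mathbf e$ by setting
$XY=X\circ Y-P(X,Y)\mathbf e$. Let $L_X$ denote multiplication by $X$. By
Step~1, $[L_X,L_Y]$ kills $\mathbf e$ and sends each $Z\in\hat E$ to a multiple
$\gamma(X,Y,Z)\mathbf e$. Modulo $\mathbf e$, the Jacobi identity for
$L_U,L_X,L_Y$ reads
\begin{equation*}
\gamma(X,Y,Z)U+\gamma(Y,U,Z)X+\gamma(U,X,Z)Y=0.
\end{equation*}
Since $\dim\hat E\geq3$, we get $\gamma=0$, and $\cA$ is associative.

For vector fields $Y,Z$ tangent to $\cS$, the derivatives along $Y$ of $\exp(X)$
and $\exp(X)Z$ are $\exp(X)Y$ and $\exp(X)(D_YZ-P(Y,Z)\mathbf e)$. Hence the
hyperplane $\exp(X)(\R\mathbf e\oplus T_X\cS)$ in $\cA$ is independent of
$X\in\cS$. Fix $X^0\in\cS$, with mean $\sigma$, and define $\tau\in\cA^*$ by
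$\tau(\mathbf e)=0$ and $\tau(Y)=Y(\sigma)$ for $Y\in\hat E$. We conclude that
\begin{equation}\label{eq:tau}
\tau\bigl(\exp(X-X^0)\bigr)=0\qquad\text{for all } X\in\cS.
\end{equation}
The bilinear form $\tau(UU')$ on $\cA$ restricts to $V(\sigma)$ on $H_\sigma$.
The vector $\mathbf e$ is null and orthogonal to $H_\sigma$, and
$\tau(\mathbf e\nu)=1$. So this form has signature $(n+1,1)$.

\smallskip\noindent{\it Step 3.} Write $\cA$ as a product of local algebras.
These are mutually orthogonal, so all but one of them, say $\cA_0$, are positive
definite. On a positive definite factor the multiplication operators are
self-adjoint, hence diagonalizable, so the factor is $\R$. It contributes to
\eqref{eq:tau} a term $c_ie^{\lambda_i}$, where $c_i>0$ and $\lambda_i$ is the
corresponding component of $X-X^0$. There are three possibilities for $\cA_0$.

If $\cA_0=\R$, it contributes $-ce^\lambda$ with $c>0$.

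If $\cA_0$ has residue field $\C$, it contains a square root of $-1$, and
multiplication by this reverses the sign of the form. Since the index is one,
$\cA_0=\C$. It contributes $-ce^\lambda\cos y$ with $c>0$, where $y$ is the
imaginary part up to a constant.

Otherwise $\cA_0=\R\oplus\fm$, with $\fm\neq0$ a nilpotent ideal. Then
$\fm^\perp$ is a one-dimensional ideal, so it lies in $\fm$, and $\tau$ is
nonzero on it. The quotient $\fm/\fm^\perp$ is positive definite. Nilpotent
self-adjoint operators on it vanish, so $\fm^2\subseteq\fm^\perp$ and $\fm^3=0$.
The component $\lambda+\xi$, with $\xi\in\fm$, therefore contributes
\begin{equation*}
e^\lambda\bigl(\tau(1)+\tau(\xi)+\tfrac12\tau(\xi^2)\bigr)
=-e^\lambda\bigl(y_0-\tfrac12|y'|^2\bigr)
\end{equation*}
for suitable affine coordinates $(y_0,y')$ on $\fm$.

In each case we divide~\eqref{eq:tau} by $e^\lambda$, and by $c$ in the first
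two cases. This gives the equation of $\cS_b$, where $x_i$ is
$\lambda_i-\lambda$ plus a constant. The functions $(x,y)$ are affine
coordinates on $\cA/\R\mathbf e=\hat E$.
\end{proof}

\subsection{Positivity}

A translation of $\hat E$ only multiplies $\mu$ by an exponential, so we may
take $(x,y)$ to be linear coordinates. Write $\nu=(\alpha,\beta)$, and let
$\cC_b$ be the closed convex region $\sum_i e^{x_i}\leq b(y)$. Since $\hat k$ is
convex and increases along $\nu$, the vector $\nu$ points out of $\cC_b$ along
$\cS$. So it is not a recession direction of $\cC_b$, which means that $\beta$
is active or some $\alpha_i$ is positive. For any such $\nu$, the function
\begin{equation*}
\hat k_\nu(X)=\min\{s:X-s\nu\in\cC_b\}
\end{equation*}
is analytic on the convex open set $\Omega=\mathrm{int}\,\cC_b+\R\nu$. We say
that $\nu$ is {\it admissible} if $\exp\hat k_\nu$ is the Laplace transform on
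$\Omega$ of a positive measure. By Lemma~\ref{l:laplace}, it suffices that this
hold near one point. The measure is then carried by the hyperplane
$E=\{\g{\nu,Y}=1\}$ of $\hat E^*$. It generates an exponential family on $E$,
since $\cS_b$ has definite second fundamental form.

It remains to find the admissible vectors.

\begin{thm}\label{t:cubic}
For $n\geq2$, the natural exponential families satisfying~\eqref{eq:bf} are, up
to affine equivalence, those defined by the functions $\hat k_\nu$, where
$\nu=(\alpha,\beta)$ satisfies one of the following conditions\textup:
\begin{enumerate}
\item $\beta$ is active and no $\alpha_i$ is positive\textup;
\item $\beta$ is passive and exactly one $\alpha_i$ is positive\textup;
\item $\beta=0$ and, for some positive integer $N$, the $N\alpha_i$ are integers
$\leq1$, at least two of which equal $1$.
\end{enumerate}
\end{thm}

We prove necessity by setting some of the $e^{x_i}$ equal to zero. Fix an index
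$i$, and suppose that $\beta$ is active or that $\alpha_j>0$ for some $j\neq i$.
Omitting $x_i$ and $\alpha_i$ then gives data $\nu'$, $\Omega'$ of the same kind
in one dimension less. For $X'=((x_j)_{j\neq i},y)\in\Omega'$, put
\begin{equation*}
h(s)=b(y-s\beta)-\sum_{j\neq i}e^{x_j-\alpha_js},\qquad
z(s)=e^{\alpha_is}h(s),
\end{equation*}
where $b$ is extended analytically to all $y$. Then $s_0=\hat k_{\nu'}(X')$ is a
zero of $h$ with $h'(s_0)>0$. Let $z_+\in(0,\infty]$ be the supremum of $z$ on
the maximal interval $(s_0,s_1)$ where $h>0$.

\begin{lemma}\label{l:series}
If $\nu$ is admissible, then $\exp\hat k_\nu=w(e^{x_i})$, where $w$ is a power
series whose coefficients are Laplace transforms on $\Omega'$ of positive
measures. In particular $\nu'$ is admissible. For fixed $X'$, the series $w$
converges on the disc of radius $z_+$, and $w(z(s))=e^s$ on any interval
containing $s_0$ on which $|z(s)|<z_+$.
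\end{lemma}
\begin{proof}
The equation for $s=\hat k_\nu$ is $z(s)=e^{x_i}$. By the inverse function
theorem, $e^s$ is an analytic function $w$ of $e^{x_i}$ near $0$. By
Lemma~\ref{l:laplace}(i), the measure is therefore carried by $\{Y_i\in\N\}$,
and the coefficients of $w$ are the Laplace transforms of its slices. The
constant coefficient is $\exp\hat k_{\nu'}$. The series converges whenever
$(x_i,X')\in\Omega$, that is, whenever $e^{x_i}<z_+$. The last assertion follows
by analytic continuation in $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t:cubic}}]
Let $\nu$ be admissible. In what follows we arrange that $s_0=0$, so $w(0)=1$.

Suppose first that $\beta$ is active and $\alpha_1>0$. Omit all the $x_j$ with
$j\neq1$, and apply the lemma with $i=1$. For a suitable choice of $y$, the
function $h(s)$ is a positive multiple of
\begin{equation*}
\sin|\beta|s,\qquad s,\qquad\text{or}\qquad s(c-s),
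\end{equation*}
and in the last case we can take $c>0$ as large as we like. In the first case
$|z(s)|<z(-s)\leq z_+$ on $(-\pi/|\beta|,0)$. Letting $s\to-\pi/|\beta|$ gives
$w(0)=e^{-\pi/|\beta|}$, a contradiction. In the second case $z_+=\infty$. In
the third, $z_+\geq z(c/2)$ grows at least quadratically in $c$, whereas
$\sup_{s\leq0}|z(s)|=O(c)$. So in both these cases $|z(s)|<z_+$ for all
$s\leq0$. Letting $s\to-\infty$ gives $w(0)=0$, again a contradiction. Thus an
active $\beta$ leads to (i).

Suppose next that $\beta$ is passive and that we are not in case (ii), so that,
say, $\alpha_2\geq\alpha_1>0$. Omit all the other $x_j$, and apply the lemma
with $i=2$. Choose $y$ and $x_1$ with $e^{x_1}=b(y)=:c$. Setting $\beta_0=0$ if
$\beta=0$, we have
\begin{equation*}
z(s)=e^{\alpha_2s}(c-\beta_0s)-c\,e^{(\alpha_2-\alpha_1)s}.
\end{equation*}
If $\beta=0$ then $z_+=\infty$. If $\beta_0>0$, we take $c$ so large that
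$h'(0)>0$ and $z_+>c$; this is possible because
$e^{\alpha_2s}-e^{(\alpha_2-\alpha_1)s}$ is unbounded above. As $h$ is concave,
we have $-c\leq z(s)\leq0$ for $s\leq0$, so $w(z(s))=e^s$ for all $s\leq0$.

If $\alpha_2>\alpha_1$, then letting $s\to-\infty$ gives $w(0)=0$, which is
impossible. Hence $\alpha_2=\alpha_1$, and $w$ vanishes at $-c$, to some order
$N\geq1$. This means that $e^s$ is asymptotic to a constant multiple of
$\bigl(e^{\alpha_1s}(c-\beta_0s)\bigr)^N$ as $s\to-\infty$. Therefore
$N\alpha_1=1$ and $\beta_0=0$. So $\beta=0$, and all the positive $\alpha_i$ are
equal to $1/N$.

Now let $\alpha_j\leq0$, and omit all the $x_i$ except $x_1,x_2,x_j$. The
coefficient of $e^{x_j}$ in $\exp\hat k_\nu$ is a positive function of $y$ times
$(e^{x_1}+e^{x_2})^{N(1-\alpha_j)}$, and it is a Laplace transform. As in the
proof of the lemma, the Taylor series of $(1+z)^{N(1-\alpha_j)}$ must then
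converge for all $z$. So $N\alpha_j$ is an integer, and we have (iii).

For the converse we use first passage times, as Letac and Mora did for
$n=1$~\cite{LM}. Define a function $\psi$ as follows. In case (i), let
\begin{equation*}
\psi=\textstyle\sum_i e^{x_i}-b(y)\qquad\text{or}\qquad
\psi=y-\frac\pi2+\arcsin\bigl(\sum_i e^{x_i}\bigr),
\end{equation*}
according as $b$ is of the third kind, or $b=\cos$ and (without loss of
generality) $\beta>0$. In cases (ii) and (iii), let
\begin{equation*}
\psi=\log\textstyle\sum_{\alpha_i>0}e^{x_i}
-\log\bigl(b(y)-\sum_{\alpha_i\leq0}e^{x_i}\bigr).
\end{equation*}
In every case there is a point $X^0\in\cS_b$ with $d\psi_{X^0}(\nu)>0$, near
which $\cS_b=\{\psi=0\}$.

In case (i), $\psi(X^0+\cdot)$ is the exponent of a L\'evy process $Y_t$. It is
the sum of a drift, a brownian motion (if $q>0$) and a compound Poisson process
with jumps in $\N^m$; here we use that $\arcsin$ has nonnegative Taylor
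coefficients. Hence $\g{\nu,Y_t}$ has no positive jumps.

For cases (ii) and (iii), recall that
$\bigl(b(y)-\sum_{\alpha_i\leq0}e^{x_i}\bigr)^{-p}$ is a Laplace transform for
all $p>0$. Its measure is carried by $Y_i\in\N$, and by $Y_0\leq0$ if $b$ is of
the third kind. So in case (ii), $\psi(X^0+\cdot)$ is again the exponent of a
L\'evy process for which $\g{\nu,Y_t}$ has no positive jumps. In case (iii), it
is the cumulant function of the step of a random walk $Y_t$, and the steps of
$N\g{\nu,Y_t}$ are integers $\leq1$.

Let $\theta$ be the first time at which $\g{\nu,Y_t}\geq1$. In all cases
$\g{\nu,Y_\theta}=1$ when $\theta<\infty$. For $X\in\cS_b$ near $X^0$, the
process $\exp\g{X-X^0,Y_t}$ is a martingale. Under the probability
${\mathbb P}_X$ which it defines, $\g{\nu,Y_t}$ has mean $t\,d\psi_X(\nu)>0$, so
$\theta$ is almost surely finite. Thus
\begin{equation*}
{\mathbb E}\bigl[\exp\g{X-X^0,Y_\theta};\ \theta<\infty\bigr]
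={\mathbb P}_X(\theta<\infty)=1.
\end{equation*}
The law of $Y_\theta$, multiplied by $e^{-\g{X^0,Y}}$, therefore has Laplace
transform $\exp\hat k_\nu$ near $X^0$. So $\nu$ is admissible, and the resulting
family satisfies~\eqref{eq:bf} by Proposition~\ref{p:hyp}.
\end{proof}

\begin{rem}
For $n=1$, the same list consists of the twelve types of~\cite{morris,LM}. For
$b=1$ we get the binomial, negative binomial and Tak\'acs families. For $b=\cos$
we get the hyperbolic, strict arcsine and large arcsine families. For $b=y_0$ we
get the Poisson, Abel, gamma and Ressel families, and for
$b=y_0-\frac12y_1^2$ the gaussian and inverse gaussian families.
\end{rem}

\subsection{The orthotoric case}

In dimension one, the cumulant function is recovered from the variance function
by the quadratures $du=d\sigma/V$ and $dk=\sigma\,d\sigma/V$. We end by noting
that when the hamiltonian $2$-form has maximal order, a family in any dimension
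is likewise governed by a single polynomial in one variable.

\begin{prop}
Suppose that $n\geq2$, that $V$ has the form~\eqref{eq:main}, and that $a$ is a
cyclic vector for $\Phi_0$. Then the elementary symmetric functions of the
eigenvalues $\xi_1,\ldots,\xi_n$ of $\Phi$ are affine coordinates on $E$. Taking
them as the $\sigma_r$, there is a polynomial $F$ of degree at most $n+2$ such
that on a dense open set
\begin{gather*}
V_{rs}=\sum_{j=1}^n\frac{F(\xi_j)}{\prod_{l\neq j}(\xi_j-\xi_l)}\,
\frac{\partial\sigma_r}{\partial\xi_j}\frac{\partial\sigma_s}{\partial\xi_j},\\
du^r=(-1)^{r-1}\sum_{j=1}^n\frac{\xi_j^{n-r}\,d\xi_j}{F(\xi_j)},\qquad\quad
dk=\sum_{j=1}^n\frac{\xi_j^{n}\,d\xi_j}{F(\xi_j)}.
\end{gather*}
\end{prop}
\begin{proof}
By Proposition~\ref{p:parallel},
$\det(t-\Phi)=\det(t-\Phi_0)-\g{\mathrm{adj}(t-\Phi_0)a,\sigma}$. The
coefficients are affine in $\sigma$, and they are independent because $a$ is
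cyclic. So $\Phi$ has order $n$, and $g$ is Bochner-flat by
Proposition~\ref{p:order}. By~\cite[\S\S3.4, 5.4]{ACG}, $g$ is then orthotoric,
and its $n$ functions of one variable all equal one polynomial $F$ of degree at
most $n+2$. The formulae are those given there for the Gram matrix, the
pluriharmonic coordinates and the K\"ahler potential.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abreu} M. Abreu,
{\it K\"ahler geometry of toric varieties and extremal metrics},
Int. J. Math. {\bf 9} (1998) 641--651.

\bibitem{ACG} V. Apostolov, D.~M.~J. Calderbank and P. Gauduchon,
{\it Hamiltonian $2$-forms in K\"ahler geometry, I General theory},
J. Diff. Geom. {\bf 73} (2006) 359--412.

\bibitem{diag} S.~K. Bar-Lev, D. Bshouty, P. Enis, G. Letac, I.-L. Lu and
D. Richards, {\it The diagonal multivariate natural exponential families and
their classification}, J. Theoret. Probab. {\bf 7} (1994) 883--929.

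\bibitem{bryant} R. Bryant, {\it Bochner--K\"ahler metrics},
J. Amer. Math. Soc. {\bf 14} (2001) 623--715.

\bibitem{casalis1} M. Casalis, {\it Les familles exponentielles \`a variance
quadratique homog\`ene sont des lois de Wishart sur un c\^one sym\'etrique},
C. R. Acad. Sci. Paris S\'er. I {\bf 312} (1991) 537--540.

\bibitem{casalis2} M. Casalis,
{\it The $2d+4$ simple quadratic natural exponential families on $\R^d$},
Ann. Statist. {\bf 24} (1996) 1828--1854.

\bibitem{FK} J. Faraut and A. Kor\'anyi, {\it Analysis on symmetric cones},
Oxford University Press, 1994.

\bibitem{FH} B. Fu and J.-M. Hwang, {\it Uniqueness of equivariant
compactifications of $\C^n$ by a Fano manifold of Picard number $1$},
Math. Res. Lett. {\bf 21} (2014) 121--125.

\bibitem{has1} A. Hassairi, {\it La classification des familles exponentielles
naturelles sur $\R^n$ par l'action du groupe lin\'eaire de $\R^{n+1}$},
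C. R. Acad. Sci. Paris S\'er. I {\bf 315} (1992) 207--210.

\bibitem{has2} A. Hassairi, {\it Les $(d+3)$ $G$-orbites de la classe de
Morris--Mora des familles exponentielles de $\R^d$},
C. R. Acad. Sci. Paris S\'er. I {\bf 317} (1993) 887--890.

\bibitem{KN} S. Kobayashi and T. Nagano,
{\it On filtered Lie algebras and geometric structures}, I--IV,
J. Math. Mech. {\bf 13}--{\bf 15} (1964--1966).

\bibitem{laha} R.~G. Laha and E. Lukacs,
{\it On a problem connected with quadratic regression},
Biometrika {\bf 47} (1960) 335--343.

\bibitem{letac} G. Letac, {\it Le probl\`eme de la classification des familles
exponentielles naturelles de $\R^d$ ayant une fonction variance quadratique}, in
Probability Measures on Groups IX, Lecture Notes in Math. 1379,
Springer-Verlag, Berlin, 1989, 192--216.

\bibitem{LM} G. Letac and M. Mora,
{\it Natural real exponential families with cubic variance functions},
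Ann. Statist. {\bf 18} (1990) 1--37.

\bibitem{MT} M. Matsumoto and S. Tanno,
{\it K\"ahlerian spaces with parallel or vanishing Bochner curvature tensor},
Tensor N. S. {\bf 27} (1973) 291--294.

\bibitem{meixner} J. Meixner, {\it Orthogonale Polynomsysteme mit einer
besonderen Gestalt der erzeugenden Funktion},
J. London Math. Soc. {\bf 9} (1934) 6--13.

\bibitem{MS} S. Merkulov and L. Schwachh\"ofer,
{\it Classification of irreducible holonomies of torsion-free affine
connections}, Ann. of Math. {\bf 150} (1999) 77--149.

\bibitem{molitor} M. Molitor,
{\it Exponential families, K\"ahler geometry and quantum mechanics},
J. Geom. Phys. {\bf 70} (2013) 54--80.

\bibitem{morris} C.~N. Morris,
{\it Natural exponential families with quadratic variance functions},
Ann. Statist. {\bf 10} (1982) 65--80.

\bibitem{shima} H. Shima, {\it The geometry of Hessian structures},
World Scientific, 2007.

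\bibitem{widder} D.~V. Widder, {\it The Laplace transform},
Princeton University Press, 1941.

\end{thebibliography}
\end{document}
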